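# Exact minimax rates for transport distances in equal and different dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The empirical estimator of the Wasserstein distance $W_1$ in dimension $d\ge3$ has error of order $n^{-1/d}$. The best known minimax lower bound is $(n\log n)^{-1/d}$, and Niles-Weed and Rigollet asked for the gap to be closed. We prove that the minimax rate is $n^{-1/d}$. Thus the logarithmic gain available for total variation does not occur for $W_1$. We also determine the exact rate for every transport cost $W_p^p$ above the critical dimension. For measures of different dimensions, we do the same for the Cai–Lim functionals $\widehat W_1$ and $\widehat W_2^2$ and for the squared Gromov–Wasserstein distance. The proof hides one bit by recursive secret sharing and builds a Euclidean transport problem that decodes it.

## 1. Introduction

Let $\mu$ and $\nu$ be probability measures on the closed unit balls $\mathbb B^d$ and $\mathbb B^{d'}$, where $d\le d'$. When $d=d'$, they can be compared by the Wasserstein distance $W_p$, $p\ge1$. For general $d\le d'$, Cai and Lim [CL] introduced
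$$\widehat W_p(\mu,\nu)=\inf\big\{W_p\big(\mu,(y\mapsto Vy+b)_\#\nu\big):\ V\in\mathbb R^{d\times d'},\ VV^{\mathsf T}=I_d,\ b\in\mathbb R^d\big\}.$$
The main alternative is the Gromov–Wasserstein distance of Mémoli [Me], which we take in its quadratic form
$$\mathrm{GW}^2(\mu,\nu)=\min_{\pi}\iint\big(|x-x'|^2-|y-y'|^2\big)^2\,d\pi(x,y)\,d\pi(x',y').$$
Here $\pi$ ranges over the couplings of $\mu$ and $\nu$.

In applications, the measures are seen only through samples. For a functional $\Phi$, define the minimax risk
$$R_n(\Phi)=\inf_{\widehat\Phi}\ \sup_{\mu,\nu}\ \mathbb E\,|\widehat\Phi-\Phi(\mu,\nu)|,$$
where $\widehat\Phi$ uses $n$ independent samples from each measure. The *plug-in estimator* evaluates $\Phi$ at the empirical measures $\mu_n,\nu_n$. Write $\bar p=\min(p,2)$.

### Previous results

The following bounds on the expected error of the plug-in estimator hold uniformly in $\mu,\nu$.

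- For $W_p^p$ with $d>2\bar p$, the error is $O(n^{-\bar p/d})$ [Du, CRLVP, MN, HSM].
- For $W_p$ with $d>2p$, it is $O(n^{-1/d})$ [FG]. On pairs with $W_p\ge\delta$, where $0<\delta\le3/4$, it is $O(\delta^{1-\bar p}n^{-\bar p/d})$ [KW2, Theorem 3.1].
- For $\mathrm{GW}^2$ with $d\ge5$, it is $O(n^{-2/d})$ [ZGMS, Theorem 4.2].

The best known lower bounds lose a power of $\log n$. Liang [Li] proved $R_n(W_1)\gtrsim n^{-1/d}\log\log n/\log n$. Niles-Weed and Rigollet [NR] proved $R_n(W_p)\gtrsim(n\log n)^{-1/d}$, and called closing the gap "an interesting and fundamental question". Manole and Niles-Weed [MN] obtained $(n\log n)^{-\bar p/d}$ for $W_p^p$. Logarithmic gaps also remain in the recent bounds of Kato and Wang for $\mathrm{GW}^2$ [KW1] and for separated pairs [KW2].

The logarithm comes from a reduction to estimating total variation. For that problem, optimal estimators really do gain a logarithmic factor over the plug-in estimator [VV, JHW].

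### New results

All statements are for sufficiently large $n$.

**Theorem A.** If $p\ge1$ and $d'=d>2\bar p$, then
$$R_n(W_p^p)\asymp n^{-\bar p/d}.$$
In particular, $R_n(W_1)\asymp n^{-1/d}$ for $d\ge3$, and $R_n(W_2^2)\asymp n^{-2/d}$ for $d\ge5$.

**Theorem B.** If $3\le d\le d'$, then $R_n(\widehat W_1)\asymp n^{-1/d}$. If $5\le d\le d'$, then
$$R_n(\widehat W_2^2)\asymp R_n(\mathrm{GW}^2)\asymp n^{-2/d}.$$

**Theorem C.** Let $p>1$, $d'=d>2p$ and $\zeta>0$.

1. Uniformly for $n^{-1/d+\zeta}\le\delta\le1/10$, the minimax risk for $W_p$ over pairs with $W_p\ge\delta$ is of order $\delta^{1-\bar p}n^{-\bar p/d}$.
2. Without separation, $R_n(W_p)\ge c_\zeta\, n^{-1/d}(\log n)^{-\zeta}$.

The plug-in estimator is therefore optimal up to a constant in Theorems A, B and C(1). By C(2), no estimator of $W_p$ gains any fixed power of $\log n$. The lower bounds are the new part, and they hold even when $\nu$ is known.

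We do not settle the critical dimension $d=2\bar p$, and C(2) leaves a factor $(\log n)^{o(1)}$. Our hard instances are finitely supported, and the constants are very small.

### Outline

A bit at the root of a tree is passed down through about $\log\log n$ levels, with fresh random masks at every level. Each level squares the statistical signal, up to a controlled factor (Section 3). A minimum-cost flow problem nevertheless recovers the bit, because its relative loss at level $l$ is only $O(l^{-2})$ (Section 2). We realize this flow problem in $\mathbb R^d$ so that the leaves occupy a constant fraction of the volume and of the mass (Section 4).

Some ingredients have well-known ancestors. Tree processes in which a single path carries no information, although all the leaves together do, appear in [Mo] and are related to secret sharing [Sh]. Our layout is a variant of the H-tree from circuit design. We also use the classical fact that points on two skew lines can have a complete bipartite pattern of Voronoi adjacencies.

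**Conventions.** Throughout, $d\ge3$. Constants $c,C>0$ depend only on $d,d',p$ unless stated otherwise. We write $[M]=\{0,\dots,M-1\}$, and $\|\cdot\|$ is the $L^1$ norm of a signed measure.

We will use the following observation repeatedly.

**Lemma 1 (decoupling).** Let $\mu=\sum_i\mu_i$ and $\nu=\sum_i\nu_i$ be finitely supported, with $\mu_i$ and $\nu_i$ of equal mass. Suppose a cost function is at most $a$ on every $\operatorname{supp}\mu_i\times\operatorname{supp}\nu_i$, and exceeds $a$ on $\operatorname{supp}\mu_i\times\operatorname{supp}\nu_j$ for $i\ne j$. Then every optimal coupling sends each $\mu_i$ to $\nu_i$.

*Proof.* In any coupling, the mass leaving cluster $i$ equals the mass entering it. If this mass is positive for some $i$, rematching all such mass within the clusters strictly lowers the cost. ∎

## 2. Gates

For a finite set $X$ and $z,z'\in\mathbb R^X$, put
$$\rho(z,z')=\max_{x\in X}\,(z'(x)-z(x)).$$
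This function satisfies the triangle inequality. A function $f:\mathbb R^X\to\mathbb R$ is called *topical* if $f(z')-f(z)\le\rho(z,z')$ for all $z,z'$. Equivalently, $f$ is nondecreasing and $f(z+t\mathbf 1)=f(z)+t$.

Let $q\ge2$ be a power of two. Put $M_q=q^2-1$ and $T_q=\{0,\dots,M_q\}^{\mathbb Z_q}$. For $\sigma\in\mathbb Z_q$, define the signed measure
$$\lambda_\sigma=M_q^{-q}\sum_{u\in[M_q]^{\mathbb Z_q}}(\delta_{u+e_\sigma}-\delta_u)$$
on $T_q$. The sum telescopes in direction $e_\sigma$, and
$$\lambda_\sigma(T_q)=0,\qquad \|\lambda_\sigma\|=\frac2{M_q},\qquad \int u(\sigma')\,d\lambda_\sigma(u)=\mathbf 1_{\{\sigma=\sigma'\}}.\tag{1}$$
The *defect* of a topical function $f$ on $\mathbb R^{\mathbb Z_q}$ is
$$D_\sigma(f)=1-\int f\,d\lambda_\sigma\in[0,1].$$

A *gate from $q'$ to $q$* consists of:

- a finite set $\mathcal A$ of *masks*, with state space $\Omega=\mathbb Z_q\times\mathcal A$ and projection $\tau:\Omega\to\mathbb Z_q$;
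- an integer $K\ge2$;
- a list of $N$ *children* $(\sigma_i,z_i)$, where $N$ is a power of two, $\sigma_i:\Omega\to\mathbb Z_{q'}$ and $z_i\in\mathbb Z^\Omega$.

A topical function $f$ on $\mathbb R^\Omega$ induces topical functions
$$f_i(t)=f(z_i+t\circ\sigma_i)\ \text{ on }\mathbb R^{\mathbb Z_{q'}},\qquad f^+(u)=K^{-1}f(Ku\circ\tau)\ \text{ on }\mathbb R^{\mathbb Z_q}.$$
The gate has *efficiency* $\kappa\in(0,1]$ if, for every such $f$ and every $\omega\in\Omega$,
$$\frac1N\sum_{i=1}^N D_{\sigma_i(\omega)}(f_i)\ \ge\ \kappa\,D_{\tau(\omega)}(f^+).\tag{2}$$
It is *masking* if, for every $i$ and $\sigma\in\mathbb Z_q$, the symbol $\sigma_i(\sigma,a)$ is uniform on $\mathbb Z_{q'}$ when $a$ is uniform on $\mathcal A$. Its *node set* is
$$Z=\{z_i+t\circ\sigma_i:\ i\le N,\ t\in T_{q'}\}\cup\{Ku\circ\tau:\ u\in T_q\}.$$

**Lemma 2.** Let $q,q'\ge2$ be powers of two. Put $H=(q')^q$, $M=M_q$ and $M'=M_{q'}$. Let $P\ge q^2q'(2H+M')$ be a power of two, and let $\mathcal A$ be $\mathbb Z_{q'}$ or $\{0\}$. There is a gate from $q'$ to $q$ with mask set $\mathcal A$ and
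$$K=P-2H-M',\qquad N=HP^{|\Omega|}q^{2q},\qquad \kappa=(1-1/q')(1-1/q)^2.$$
It is masking if $\mathcal A=\mathbb Z_{q'}$. Moreover, $|Z|\le N^2$, and $\|z\|_\infty\le N$ for $z\in Z$.

*Proof.* Intervals in this proof consist of integers. Index the children by the triples $(h,y,u)$ with
$$h:\mathbb Z_q\to\mathbb Z_{q'},\qquad y\in Y:=[-H-M',K+H)^\Omega,\qquad u\in T_q.$$
The child $(h,y,u)$ has symbol map $\sigma_h(\sigma,a)=a+h(\sigma)$ and offset $y+Ku\circ\tau$. The value of $N$ and the masking property are immediate. Every point of $Z$ has the form $y+Ku\circ\tau$ with $y\in[-P,P)^\Omega$ and $u\in T_q$, which gives the size bounds.

To prove (2), fix $f$ and $\omega=(\sigma,a)$. For $E\subseteq\Omega$ put
$$g_E(z)=1+f(z)-f(z+\mathbf 1_E)\ge0,$$
and write $g=g_{\{\omega\}}$. Let $E_h=\{\omega':\sigma_h(\omega')=\sigma_h(\omega)\}$. The defect of child $(h,y,u)$ in (2) is the average over $t\in[M']^{\mathbb Z_{q'}}$ of
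$$g_{E_h}(Ku\circ\tau+y+t\circ\sigma_h).$$

*Step 1: from the children's symbols to the state $\omega$.* Each $\omega'\ne\omega$ belongs to at most $H/q'$ of the sets $E_h$. Put $H'=H-H/q'$. Then
$$\sum_h\mathbf 1_{E_h}\le(H-H')\mathbf 1+H'e_\omega.$$
Order the maps $h$, and put $s_h=\sum_{h'<h}\mathbf 1_{E_{h'}}$. Telescoping and topicality give, for every $z$,
$$\sum_h g_{E_h}(z+s_h)\ \ge\ H'+f(z)-f(z+H'e_\omega)=\sum_{j\in[H']}g(z+je_\omega).$$
Let $Q=[-H,K)^\Omega$. We have $Q+s_h\subseteq Y+t\circ\sigma_h$ for all $h,t$, and $[K]^\Omega\subseteq Q+je_\omega$ for $j\in[H']$. Sum the last display over $z\in Ku\circ\tau+Q$, and then over $u$. Since all terms are nonnegative,
$$\sum_iD_{\sigma_i(\omega)}(f_i)\ \ge\ H'\sum_{u\in T_q}\ \sum_{y\in[K]^\Omega}g(Ku\circ\tau+y).\tag{3}$$

*Step 2: eliminating the mask.* Fix $u^\circ\in[M]^{\mathbb Z_q}$ with $u^\circ(\sigma)=0$, and $y^\circ\in[K]^\Omega$ with $y^\circ(\omega)=0$. For $0\le k\le M$, let
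$$z^k=y^\circ+K(u^\circ+ke_\sigma)\circ\tau.$$
Then $z^k+Ke_\omega\le z^{k+1}$ for $k<M$. Also
$$z^0\ge Ku^\circ\circ\tau,\qquad z^M+Ke_\omega\le K(u^\circ+Me_\sigma)\circ\tau+K\mathbf 1.$$
Consequently,
$$\begin{aligned}\sum_{k=0}^M\sum_{j\in[K]}g(z^k+je_\omega)&=\sum_{k=0}^M\big[K+f(z^k)-f(z^k+Ke_\omega)\big]\\&\ge K\big[M+f^+(u^\circ)-f^+(u^\circ+Me_\sigma)\big].\end{aligned}$$
The sum of the last bracket over $u^\circ$ is $M^qD_\sigma(f^+)$. There are $K^{|\Omega|-1}$ choices of $y^\circ$, and distinct quadruples $(u^\circ,y^\circ,k,j)$ index distinct terms in (3). Hence
$$\sum_iD_{\sigma_i(\omega)}(f_i)\ge H'K^{|\Omega|}M^qD_\sigma(f^+).$$
After division by $N$, the coefficient is $(1-1/q')(K/P)^{|\Omega|}(1-q^{-2})^q$. Since $|\Omega|\le qq'$ and $K/P\ge1-1/(q^2q')$, Bernoulli's inequality shows that it is at least $\kappa$. ∎

We may also repeat every child $2^j$ times. This multiplies $N$ by $2^j$ and preserves $K$, $\kappa$, $Z$ and the masking property. All gates below are those of Lemma 2, possibly with such repetition.

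## 3. Hiding a bit in a tree

A *scheme* is a sequence of gates $G_1,\dots,G_L$, where $G_l$ goes from $q_{l-1}$ to $q_l$, $q_0=2$, and $G_1$ is masking. The parameters of $G_l$ carry the subscript $l$. Put
$$2^{J_l}=\prod_{k\le l}N_k,\qquad A_l=\prod_{k\le l}K_k,\qquad \bar\kappa_l=\prod_{k\le l}\kappa_k,\qquad S_l=\max_{k\le l}N_k^2,$$
with empty products equal to $1$. Write $J=J_L$.

The scheme defines a tree. Its root has level $L$, and each vertex $w$ of level $l\ge1$ has $N_l$ children $w_i$ of level $l-1$. There are $2^J$ leaves.

A *configuration* $\theta$ consists of a type in $\mathbb Z_{q_L}$ for the root and a mask at every internal vertex. It determines all other types recursively. If $w$ has type $\sigma_w$ and mask $a_w$, then its state is $\omega_w=(\sigma_w,a_w)$, and $w_i$ has type $\sigma_i(\omega_w)$.

Let $\Pi_0$ and $\Pi_1$ be the laws of $\theta$ with independent uniform masks and root type $0$ and $1$, respectively.

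**Lemma 3.** Suppose that, given $\theta$, we make independent observations at the leaves. At leaf $w$ the law is $Q_{w,\sigma_w}$, where $\|Q_{w,0}-Q_{w,1}\|\le\eta_0$. Define
$$\eta_l=\begin{cases}2(N_l\eta_{l-1})^2&\text{if $G_l$ is masking},\\ N_l\eta_{l-1}&\text{otherwise}.\end{cases}\tag{4}$$
Then the laws of the observations under $\Pi_0$ and $\Pi_1$ differ by at most $\eta_L$ in norm.

*Proof.* For any vertex $w$, let $Q_{w,\sigma}$ be the law of the observations below $w$ when it has type $\sigma$, averaged over the masks in its subtree. We show by induction that $\|Q_{w,\sigma}-Q_{w,\sigma'}\|\le\eta_l$ at level $l$. If $\mathcal A_l=\{0\}$, this is the usual bound for product measures.

Suppose $G_l$ is masking, and write $N=N_l$ and $\eta=\eta_{l-1}$. We may assume $N\eta\le1$, since otherwise $\eta_l>2$. Write $Q_{w_i,\sigma}=\bar Q_i+R_{i,\sigma}$, where $\bar Q_i$ is the average over all types. Then $\|R_{i,\sigma}\|\le\eta$, and
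$$Q_{w,\sigma}=\mathbb E_a\bigotimes_i\big(\bar Q_i+R_{i,\sigma_i(\sigma,a)}\big).$$
Expand the product. Terms with exactly one factor $R$ vanish by the masking property. Thus, for every $\sigma$,
$$\Big\|Q_{w,\sigma}-\bigotimes_i\bar Q_i\Big\|\le(1+\eta)^N-1-N\eta\le(N\eta)^2.$$
The triangle inequality completes the induction. ∎

## 4. A Euclidean transport problem that reads the bit

Fix $p\ge1$. We attach three numbers to a scheme:
$$\mathfrak m=\sum_{l=1}^L\frac{|\Omega_l|J_l^3}{A_{l-1}},\qquad \mathfrak b=\sum_{l=1}^L\frac{|\Omega_l|J_l^3\,2^{pJ_l/d}}{A_{l-1}},\qquad \mathfrak e=\min_{1\le l\le L}\frac{2^{pJ_{l-1}/d}}{J_l^{2p}S_l^3A_{l-1}}.$$
They will control the mass per leaf, the transport cost per leaf, and the permitted scale of the dual potentials. Note that $\mathfrak e\le1\le\mathfrak b$.

**Proposition 4.** For every scheme, there are finitely supported, mean-zero probability measures $\alpha_\theta$ and $\beta$ on $\mathbb B^d$, and numbers
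$$0\le t\le C\,\mathfrak b\,2^{-pJ/d},\qquad \Delta\ge c\,\frac{\mathfrak e\,\bar\kappa_L}{\mathfrak m}\,2^{-pJ/d},$$
with the following properties. The constants do not depend on the scheme.

1. If the root has type $0$, then $W_p^p(\alpha_\theta,\beta)\le t$. If it has type $1$, then $W_p^p(\alpha_\theta,\beta)\ge t+\Delta$.
2. Let $\varrho>0$ and $0\le n'\le\varrho2^J$. The laws under $\Pi_0$ and $\Pi_1$ of a Poisson process with intensity $n'\alpha_\theta$ differ in norm by at most $\eta_L$, computed from (4) with $\eta_0=8\varrho$.

The proof occupies the rest of this section.

### 4.1 The layout

Index the standard basis of $\mathbb R^d$ modulo $d$, and put
$$r_j=2^{j/d}\frac{j}{j+1},\qquad \gamma_j=\frac{2^{j/d}}{j^2}\qquad(j\ge1).$$
Draw a complete binary tree of height $J$ with its root at the origin. A vertex $v$ of height $j\ge1$ is joined by straight *edges of height $j$* to its children $v\pm r_je_j$. The drawing lies in a ball of radius $C2^{J/d}$.

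The subtree rooted at the child $v\pm r_je_j$ lies in the half-space
$$\{x:\ \pm(x-v)\cdot e_j\ge\gamma_j/2\}.\tag{5}$$
Indeed,
$$r_j-\sum_{1\le k<j/d}r_{j-kd}\ \ge\ 2^{j/d}\Big(\frac j{j+1}-\frac{j-1}j\Big)\ \ge\ \frac{\gamma_j}2.$$

Divide every edge of height $j$ into $2m_0j^2+1$ equal *hops*, of length $b_j$. Call their endpoints *stations*. Since $\gamma_k\ge c\gamma_j$ for all $k\ge\max(1,j-1)$, we can fix the integer $m_0=m_0(d)\ge1$ so that
$$b_j\le\gamma_k/2\qquad\text{for all }k\ge\max(1,j-1).\tag{6}$$
We have $b_j\asymp b_{j+1}\asymp\gamma_j$.

**Lemma 5.** Let $z$ be the midpoint of a hop of height $j$, and let $x$ be a station other than its endpoints. Let $k\ge j$ be the height of the smallest subtree containing both. Then
$$|x-z|\ge b_j/2+c\gamma_k.$$

*Proof.* Let $I$ be the segment formed by the two top edges of that subtree.

Suppose first that $k=j$, so that $z\in I$.

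- If $x\in I$, then $|x-z|\ge3b_j/2$.
- If $x\notin I$ lies on an edge of height $j-1$, orthogonality gives $|x-z|^2\ge b_j^2/4+b_{j-1}^2$.
- Otherwise, (5) at height $j-1$ gives $|x-z|\ge\gamma_{j-1}/2$.

Now suppose $k>j$. Then $z$ lies in a child subtree that does not contain $x$.

- If $x$ is in the other child subtree, (5) gives $|x-z|\ge\gamma_k$.
- If $x\in I$ and $k=j+1$, orthogonality gives $|x-z|^2\ge b_j^2/4+b_k^2$.
- If $x\in I$ and $k\ge j+2$, then (5) at height $k-1$ gives $|x-z|\ge\gamma_{k-1}/2$.

In each case, (6) and the comparability of consecutive scales give the claim. ∎

We also assign a *direction* to each station. A vertex of height $j\ge0$ receives $e_{j-1}$. Along an edge of height $j$, the directions alternate between $e_{j-1}$ and $e_{j-2}$. This is consistent because the number of hops is odd. Since $d\ge3$, a hop and the directions of its two endpoints are mutually orthogonal.

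### 4.2 The network

Identify the level-$l$ vertices of the scheme's tree with the binary vertices of height $J_l$, respecting ancestry. Heights in $(J_{l-1},J_l]$, and the edges and hops of those heights, are said to have level $l$.

The *region* of a vertex $w$ of level $l\ge1$ consists of the stations in its subtree that lie in none of the subtrees of the $w_i$. In particular, it contains $w$. At every station of this region, put one *node* for each $z\in Z_l$. At every leaf, put one node for each $u\in T_2$.

Each node $v$ has a *potential* $F_v(\theta)$. Define offsets by $O_{\rm root}=0$ and
$$O_{w_i}=O_w+A_{l-1}z_i(\omega_w)\qquad\text{for $w$ of level }l.$$
A node indexed by $z$ in the region of $w$ has potential $O_w+A_{l-1}z(\omega_w)$. A node indexed by $u$ at a leaf $w$ has potential $O_w+u(\sigma_w)$. Since every $K_l\ge2$,
$$|F_v(\theta)-F_{v'}(\theta)|\le4A_{l-1}S_l\tag{7}$$
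for any two nodes in the subtree of a level-$l$ vertex.

For $u\in T_{q_l}$, *terminal $u$* of a level-$l$ vertex $w$ is the node $K_lu\circ\tau$ at station $w$. At a leaf, it is the node $u$. In both cases its potential is $O_w+A_lu(\sigma_w)$. It follows that terminal $u$ of $w_i$ has the same potential, for every $\theta$, as the nodes indexed by $z_i+u\circ\sigma_i$ in the region of $w$.

Let $\xi_{w,\sigma}$ be the measure $\lambda_\sigma/A_l$ placed on the terminals of $w$. By (1),
$$\int F_v(\theta)\,d\xi_{w,\sigma}(v)=\mathbf 1_{\{\sigma=\sigma_w\}}.\tag{8}$$
Define
$$\xi_\theta=\sum_{w\text{ leaf}}\xi_{w,\sigma_w}-\bar\kappa_L2^J\,\xi_{{\rm root},0}.$$
The last term does not depend on $\theta$.

Join every ordered pair of nodes at adjacent stations by an *arc* $e=(v,v')$, with cost
$$c_e=\max_\theta\,\big(F_{v'}(\theta)-F_v(\theta)\big).$$
A *flow* is a nonnegative function $\phi$ on the arcs. Its cost is $\sum_e\phi_ec_e$, and its divergence is $\sum_{e=(v,v')}\phi_e(\delta_{v'}-\delta_v)$.

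**Lemma 6.** There are capacities $m_e\ge0$, independent of $\theta$, with
$$\sum_{e\text{ of level }l}m_e\le C\,2^J|\Omega_l|J_l^3/A_{l-1}$$
for every $l$, such that the following holds. For every $\theta$ with root type $0$, there is a flow $\phi\le m$ with divergence $\xi_\theta$ and cost at most $(1-\bar\kappa_L)2^J$.

*Proof.* Fix a vertex $w$ of level $l\ge1$ and a state $\omega\in\Omega_l$. Consider the signed measure
$$\psi=\frac1{N_l}\sum_i(u\mapsto z_i+u\circ\sigma_i)_\#\lambda_{\sigma_i(\omega)}-\frac{\kappa_l}{K_l}(u\mapsto K_lu\circ\tau)_\#\lambda_{\tau(\omega)}$$
on $Z_l$. It has total mass zero and norm at most $4$. By (2), $\int f\,d\psi\le1-\kappa_l$ for every topical $f$.

We claim that $\psi_-$ can be transported to $\psi_+$ with $\rho$-cost at most $1-\kappa_l$. This is trivial if $\psi=0$. Otherwise, suppose that $f_2(z')-f_1(z)\le\rho(z,z')$ on $\operatorname{supp}\psi_-\times\operatorname{supp}\psi_+$. The function
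$$f(x)=\min_{z\in\operatorname{supp}\psi_-}\big(f_1(z)+\rho(z,x)\big)$$
is topical. It is at most $f_1$ on $\operatorname{supp}\psi_-$ and at least $f_2$ on $\operatorname{supp}\psi_+$. Hence $\int f_2\,d\psi_+-\int f_1\,d\psi_-\le1-\kappa_l$, and linear programming duality proves the claim.

Place $\psi/A_{l-1}$ on the nodes at station $w$. A move from $z$ to $z'$ can be made along two arcs, through the copy of $z'$ at an adjacent station of the region. Its cost per unit mass is at most $A_{l-1}\rho(z,z')$. This gives a flow with divergence $\psi/A_{l-1}$ and cost at most $1-\kappa_l$.

Next, terminal $u$ of $w_i$ is connected to the node $z_i+u\circ\sigma_i$ at station $w$ through copies of that node. This path has at most $CJ_l^3$ arcs, and they have cost zero in both directions. Adding flows along these paths gives a flow $\phi^{w,\omega}$ with divergence
$$\frac1{N_l}\sum_i\xi_{w_i,\sigma_i(\omega)}-\kappa_l\,\xi_{w,\tau(\omega)}.$$
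It uses only arcs of level $l$, has cost at most $1-\kappa_l$, and satisfies $\sum_e\phi^{w,\omega}_e\le CJ_l^3/A_{l-1}$.

With $l$ denoting the level of the internal vertex $w$, set
$$m=\sum_w\bar\kappa_{l-1}2^{J_l}\sum_{\omega\in\Omega_l}\phi^{w,\omega},\qquad \phi=\sum_w\bar\kappa_{l-1}2^{J_l}\phi^{w,\omega_w}.$$
There are $2^{J-J_l}$ vertices of level $l$, which gives the capacity bound. The divergence of $\phi$ telescopes to $\xi_\theta$ when the root has type $0$. Its cost is at most
$$2^J\sum_l\bar\kappa_{l-1}(1-\kappa_l)=2^J(1-\bar\kappa_L).\qquad∎$$

### 4.3 Realizing the arc costs

Let $\vartheta>0$ be a small constant. At each station, place the nodes at equally spaced points $x_v$ of a segment centered at the station and parallel to its direction. The half-length of the segment is $\vartheta$ times the shortest incident hop length.

Put $\varepsilon=c_0\mathfrak e$, where the small constant $c_0$ is chosen after $\vartheta$.

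**Lemma 7.** For each arc $e=(v,v')$ on a hop of height $j$, there is a point $y_e$ with $|x_v-y_e|\le b_j$ such that
$$|x_{v'}-y_e|^p-|x_v-y_e|^p=\varepsilon c_e,\tag{9}$$
and such that, for every node $v''$ and every $\theta$,
$$|x_{v''}-y_e|^p-|x_v-y_e|^p\ge\varepsilon\big(F_{v''}(\theta)-F_v(\theta)\big).\tag{10}$$

*Proof.* Let $v_1,v_2$ be nodes in a common subtree of height $k$, where $k$ has level $l$. By (7) and the definition of $\mathfrak e$,
$$\varepsilon|F_{v_1}(\theta)-F_{v_2}(\theta)|\le4c_0\gamma_k^p/S_l^2.\tag{11}$$

Write $b=b_j$. Choose orthonormal coordinates centered at the midpoint of the hop so that, omitting zero coordinates beyond the third,
$$x_v=(-b/2,\,s,\,0),\qquad x_{v'}=(b/2,\,0,\,s'),\qquad |s|,|s'|\le\vartheta b.$$
Consider $y=(r,s,s')$ with $|r|\le\vartheta b$. Its distances to all nodes at these two stations lie in $[b/4,b]$. Differences of their $p$th powers are therefore comparable to $b^{p-2}$ times the differences of their squares. Now
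$$|x_{v'}-y|^2-|x_v-y|^2=-2br+s^2-s'^2$$
takes every value in $[-\vartheta b^2,\vartheta b^2]$ as $r$ varies. By (11), $\varepsilon|c_e|\le Cc_0b^p$. So for small $c_0$, some such point $y_e$ satisfies (9). In particular, (10) holds for $v''\in\{v,v'\}$.

Let $l$ be the level of the hop. Each of its two stations has at most $S_l$ nodes. If $v''\ne v$ is at the station of $v$, then
$$|x_{v''}-y_e|^2-|x_v-y_e|^2=|x_{v''}-x_v|^2\ge c\vartheta^2b^2/S_l^2.$$
Together with (11), this proves (10) for small $c_0$. If $v''\neq v'$ is at the station of $v'$, the same argument proves (10) with $v'$ in place of $v$. Adding (9) then gives (10).

Finally, suppose $v''$ is at another station, and let $k$ be as in Lemma 5. The points $x_{v''}$ and $x_v$ are within $C\vartheta\gamma_k$ of their stations, and $y_e$ is within $C\vartheta\gamma_k$ of the midpoint. For small $\vartheta$, Lemma 5 gives
$$|x_{v''}-y_e|-|x_v-y_e|\ge c\gamma_k.$$
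The left side of (10) is then at least $(c\gamma_k)^p$, and (11) finishes the proof. ∎

### 4.4 Proof of Proposition 4

Identify each node $v$ with $x_v$, and define
$$\alpha^\circ_\theta=\sum_{e=(v,v')}m_e\delta_{x_v}+\xi_\theta,\qquad \beta^\circ=\sum_em_e\delta_{y_e},\qquad t_0=\sum_{e=(v,v')}m_e|x_v-y_e|^p.$$

*Root type $0$.* Take $\phi$ from Lemma 6. Then
$$\sum_{e=(v,v')}\big[(m_e-\phi_e)\delta_{(x_v,y_e)}+\phi_e\delta_{(x_{v'},y_e)}\big]$$
is a nonnegative measure with marginals $\alpha^\circ_\theta$ and $\beta^\circ$. By (9), its cost is at most
$$t_0+\varepsilon(1-\bar\kappa_L)2^J.\tag{12}$$

*Positivity.* In particular, $\alpha^\circ_\theta\ge0$ when the root has type $0$. The mass at a node of a leaf depends only on that leaf's type, and the mass at any other node is fixed. Since $G_1$ is masking, each leaf takes both types among the configurations with root type $0$. Hence $\alpha^\circ_\theta\ge0$ for every $\theta$.

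*Root type $1$.* Integrate (10) against any coupling of $\alpha^\circ_\theta$ and $\beta^\circ$. By (8), the cost of the coupling is at least
$$t_0+\varepsilon\int F_v(\theta)\,d\xi_\theta(v)=t_0+\varepsilon2^J.\tag{13}$$

*Normalization.* The common total mass $\mathsf M=\sum_em_e$ satisfies
$$2^J/3\le\mathsf M\le C\,\mathfrak m\,2^J.$$
The upper bound follows from Lemma 6. The lower bound holds because $\alpha^\circ_\theta\ge0$, while $\xi_\theta$ has negative mass $1/3$ at each leaf. Lemma 6 also gives $t_0\le C\mathfrak b2^J$.

Divide both measures by $\mathsf M$, and shrink them by a factor $c2^{-J/d}$ into a ball of radius $1/8$ centered at $e_1/2$. Then average each measure with its reflection through the origin. Call the results $\alpha_\theta$ and $\beta$. They have mean zero, and by Lemma 1 the averaging does not change the transport cost. Statement 1 and the bounds on $t$ and $\Delta$ now follow from (12) and (13).

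*Statement 2.* Consider the Poisson process with intensity $n'\alpha^\circ_\theta/\mathsf M$. Counts at distinct stations are independent given $\theta$, and away from the leaves their laws do not depend on $\theta$. The two possible intensities at a leaf differ in norm by at most $3\varrho\|\lambda_0-\lambda_1\|\le4\varrho$. The corresponding Poisson laws therefore differ in norm by at most $8\varrho$, and Lemma 3 applies. Rescaling, translating and randomly reflecting the observed points cannot increase the distance between the two laws. ∎

## 5. Equal dimensions

### 5.1 The main scheme

Let $q_l$ be the least power of two that is at least $2(l+1)^2$. Let $G_l$ be the masking gate of Lemma 2 with the least admissible $P$. For $l\ge1$,
$$|\Omega_l|\asymp l^4,\qquad \log K_l\asymp l^2\log(l+1),\qquad \log N_l\asymp l^6\log(l+1).$$
It follows that
$$\log A_l\asymp l^3\log(l+1),\qquad \log S_l\asymp l^6\log(l+1),\qquad J_l\asymp l^7\log(l+1).$$
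Thus the series defining $\mathfrak m$ converges, and the terms defining $\mathfrak e$ tend to infinity with $l$. Also $\sum_l1/q_l<\infty$. Uniformly in $L$, we obtain
$$\mathfrak m\le C,\qquad \mathfrak e\ge c,\qquad \bar\kappa_L\ge c,\qquad\text{and hence}\qquad \Delta\ge c\,2^{-pJ/d}.\tag{14}$$

The recursion (4) gives
$$2^{-L}\log(2\eta_L)=\log(2\eta_0)+\sum_{l=1}^L2^{1-l}\log N_l.$$
The series converges. So there is a constant $\varrho>0$ such that $\eta_0=8\varrho$ implies $\eta_L\le\exp(-2^L)$ for every $L$. Taking $L=\lceil\log_2(2\log n)\rceil$, we get
$$\eta_L\le n^{-2},\qquad 2^J=n^{o(1)}.\tag{15}$$

### 5.2 Many independent blocks

This subsection applies to any sequence of schemes that satisfies (15) with a fixed $\varrho$. Constants may depend on $\varrho$. Put
$$k=\big\lceil(2n/(\varrho2^J))^{1/d}\big\rceil,\qquad B=k^d.$$
Choose grid points $o_1,\dots,o_B\in\frac1{20}\mathbb B^d$ at mutual distances at least $c/k$. Let $s=c/(\Lambda k)$, where $\Lambda\ge10$ is a sufficiently large constant. The grid points are then at least $\Lambda s$ apart, and
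$$s\asymp2^{J/d}n^{-1/d}=n^{-1/d+o(1)}.\tag{16}$$

Let $\boldsymbol\theta=(\theta_1,\dots,\theta_B)$ be a tuple of configurations. We say that it has type $0$ if all its roots have type $0$, and type $1$ if all its roots have type $1$. Put
$$\mathcal T(\boldsymbol\theta)=\frac1B\sum_{i=1}^BW_p^p(\alpha_{\theta_i},\beta).$$
A function of $\boldsymbol\theta$ has *gap $g$* if its minimum over type $1$ exceeds its maximum over type $0$ by at least $g$. Thus $\mathcal T$ has gap $\Delta$. For the main scheme, (14) and (16) show that
$$s^p\,\mathcal T\ \text{ has gap }\ c\,n^{-p/d}.\tag{17}$$

**Lemma 8.** Let
$$\mu_{\boldsymbol\theta}=(1-w)\chi+\frac wB\sum_{i=1}^B(\Psi_i)_\#\alpha_{\theta_i}.$$
Here the weight $w\in(0,1]$, the probability measure $\chi$ and the maps $\Psi_i$ do not depend on $\boldsymbol\theta$. Let $\nu$ be fixed as well. If $\Phi(\mu_{\boldsymbol\theta},\nu)$ has gap $g$, then for large $n$ the minimax risk over any class containing these pairs is at least $g/8$.

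*Proof.* Use the priors $\Pi_0^{\otimes B}$ and $\Pi_1^{\otimes B}$. Consider a Poisson process with intensity $2n\mu_{\boldsymbol\theta}$. Since $2nw/B\le\varrho2^J$, Proposition 4 and (15) show that its two mixture laws differ in norm by at most $Bn^{-2}=o(1)$.

The process has at least $n$ points with a probability that tends to one and does not depend on $\boldsymbol\theta$. Conditionally on this event, $n$ of its points chosen at random form an i.i.d. sample from $\mu_{\boldsymbol\theta}$. So the two mixture laws of an $n$-sample also differ by $o(1)$. Samples from $\nu$ carry no information about $\boldsymbol\theta$.

Threshold any estimator in the middle of the gap. This defines a test whose two error probabilities sum to at least $1-o(1)$. Hence, for some $\boldsymbol\theta$, the estimator errs by at least $g/2$ with probability at least $1/2-o(1)$. ∎

We will often use the measures
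$$\mu'_{\boldsymbol\theta}=\frac1B\sum_i(x\mapsto o_i+sx)_\#\alpha_{\theta_i},\qquad \nu'=\frac1B\sum_i(y\mapsto o_i+sy)_\#\beta.$$
For large $n$ they are supported in $\frac1{10}\mathbb B^d$. By Lemma 1,
$$W_p^p(\mu'_{\boldsymbol\theta},\nu')=s^p\,\mathcal T(\boldsymbol\theta).\tag{18}$$

### 5.3 Proofs of Theorems A and C(1)

The upper bounds were recalled in Section 1. For the lower bounds we use the main scheme. The devices of adding isolated atoms and of translating one marginal follow [MN, KW2].

**The case $p\le2$.** Theorem A follows from (17), (18) and Lemma 8.

For C(1), mix $\mu'_{\boldsymbol\theta}$ in equal proportions with a point mass at $e_1$. Mix $\nu'$ in the same way with a point mass at $(1-2\delta)e_1$. By Lemma 1, the resulting pair satisfies
$$W_p^p=\tfrac12(2\delta)^p+\tfrac12s^p\,\mathcal T.$$
Since $s=o(\delta)$, we have $\delta\le W_p\le2\delta$. Hence $W_p$ has gap $c\,\delta^{1-p}n^{-p/d}$, and Lemma 8 applies.

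**The case $p>2$.** Use the blocks constructed for exponent $2$, so that $s^2\mathcal T$ has gap $cn^{-2/d}$. Let $v=\delta e_1$, with $\delta$ in the range of C(1), and put
$$E(z)=|v+z|^p-\delta^p-p\delta^{p-2}v\cdot z,\qquad Q=\tfrac p2\big(I+(p-2)e_1e_1^{\mathsf T}\big)\succeq I.$$
Taylor's formula gives
$$E(z)=\delta^{p-2}z^{\mathsf T}Qz+O(\delta^{p-3}|z|^3)\qquad(|z|\le\delta/2).$$
Also $E(z)\ge c\,\delta^{p-2}|z|^2$ for all $z$. To see this, scale to $\delta=1$, and use the expansion near zero, strict convexity on compact sets away from zero, and $p>2$ at infinity.

Define $\mu_{\boldsymbol\theta}$ and $\nu$ like $\mu'_{\boldsymbol\theta}$ and $\nu'$, but with the maps
$$x\mapsto v+o_i+sQ^{-1/2}x,\qquad y\mapsto o_i+sQ^{-1/2}y.$$
The blocks have mean zero, so every coupling $\pi$ has cost $\delta^p+\int E(x-y-v)\,d\pi$. For large $\Lambda$, Lemma 1 applies to the cost $E(x-y-v)$. Thus
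$$W_p^p(\mu_{\boldsymbol\theta},\nu)=\delta^p+\delta^{p-2}\big(s^2\mathcal T+O(s^3/\delta)\big).$$
By (16), $s^3/\delta=o(n^{-2/d})$. So $W_p^p$ has gap $c\,\delta^{p-2}n^{-2/d}$. Taking $\delta=1/10$ and applying Lemma 8 proves Theorem A.

Since $\delta\le W_p\le2\delta$, the distance $W_p$ has gap $c\,\delta^{-1}n^{-2/d}$. This proves C(1). ∎

### 5.4 Proof of Theorem C(2)

Here the total cost $t$ must also be small, so we use a periodic scheme. Fix a power of two $r\ge4$. A *round* consists of $r$ masking gates, with alphabet sizes
$$2\to r\to\cdots\to r\to2,$$
followed by one gate from $2$ to $2$ with mask set $\{0\}$. By Lemma 2, the product of the efficiencies in a round is at least $2^{-6}(1-1/r)^{3r}\ge2^{-12}$.

Let $K_*$ and $N_*$ be the products of the parameters $K$ and $N$ over a round. The last gate has $K=P-11$ and $N=64P^2$. Since $2p<d$, we can choose its $P$ so large that $K_*\ge N_*^{p/d}$. By then repeating its children a suitable power of two times, we arrange that
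$$1\le K_*/N_*^{p/d}\le2.$$

Use $R=\lceil r^{-1}\log_2(2\log n)\rceil$ identical rounds. By (4), one round replaces $\eta$ by at most $(C_r\eta)^{2^r}$, where $C_r\ge1$. Hence $\eta_L\le(C_r^2\eta_0)^{2^{rR}}$. Also $J\le C_rR$. So (15) holds with some $\varrho=\varrho_r>0$.

At every level, $|\Omega_l|,S_l\le C_r$ and $J_l\le C_rl$. Both $A_{l-1}2^{-pJ_{l-1}/d}$ and $A_{l-1}2^{-pJ_l/d}$ lie in $[c_r,C_r2^R]$, and $A_{l-1}\ge2^{l-1}$. It follows that
$$\mathfrak m\le C_r,\qquad \mathfrak b\le C_rR^4,\qquad \mathfrak e\ge c_r2^{-R}R^{-2p},\qquad \bar\kappa_L\ge2^{-12R}.$$

By Proposition 4, (16) and (18), $W_p^p(\mu'_{\boldsymbol\theta},\nu')$ is at most $t'$ for type $0$ and at least $t'+\Delta'$ for type $1$, where
$$t'\le C_rR^4n^{-p/d},\qquad \Delta'=c_r2^{-13R}R^{-2p}n^{-p/d}.$$
Therefore $W_p$ has gap
$$\frac{\Delta'}{p\,(t'+\Delta')^{1-1/p}}\ \ge\ c_r2^{-13R}R^{-2p-4}n^{-1/d}\ \ge\ c_rn^{-1/d}(\log n)^{-14/r}.$$
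Choose $r\ge14/\zeta$ and apply Lemma 8. ∎

## 6. Different dimensions: proof of Theorem B

For the lower bounds, we take $\nu$ supported on $\mathbb R^d\times\{0\}\subseteq\mathbb R^{d'}$ and use the main scheme. We must prevent the optimization over alignments from erasing the gap.

Fix affinely independent unit vectors $a_0,\dots,a_d\in\mathbb R^d$, called *anchors*. Let $\chi=\sum_j\chi_j\delta_{a_j}$ be a probability measure with distinct positive weights. A *cluster* will mean either an anchor or one of the $B$ blocks.

### 6.1 Lower bounds for the Cai–Lim distances

Let $p\in\{1,2\}$. On $\mathbb R^d\times\{0\}$, every map in the definition of $\widehat W_p$ has the form $\varphi(y)=Uy+b$ with $\|U\|_{\rm op}\le1$. The identity is one of these maps. Put $h(\varphi)=\max_{y\in\mathbb B^d}|\varphi(y)-y|$. We claim that
$$W_1(\chi,\varphi_\#\chi)\ge c_\chi\,h(\varphi)\tag{19}$$
for some $c_\chi>0$.

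Near the identity, Lemma 1 shows that the left side is $\sum_j\chi_j|\varphi(a_j)-a_j|$. This is a norm of the affine map $\varphi-\mathrm{id}$, so (19) holds there. For every $\varphi\ne\mathrm{id}$ the left side is positive, because the weights are distinct. It is also at least $h(\varphi)-4$. Compactness now proves (19).

Fix $w>0$ so small that $(1-w)c_\chi-w\ge4\sqrt w$, and set
$$\mu_{\boldsymbol\theta}=(1-w)\chi+w\mu'_{\boldsymbol\theta},\qquad \nu=(1-w)\chi+w\nu'.$$
Let $\varphi$ attain $\widehat W_p(\mu_{\boldsymbol\theta},\nu)$. Comparison with the identity gives $\widehat W_p\le2s\sqrt w$. Since $W_1$ is a norm of the difference of the two measures,
$$2s\sqrt w\ \ge\ W_1(\mu_{\boldsymbol\theta},\varphi_\#\nu)\ \ge\ (1-w)c_\chi h(\varphi)-w\big(h(\varphi)+2s\big).$$
Hence $h(\varphi)\le s$. By Lemma 1, optimal transport from $\mu_{\boldsymbol\theta}$ to $\varphi_\#\nu$ stays within clusters.

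For $p=1$, this and (19) give
$$W_1(\mu_{\boldsymbol\theta},\varphi_\#\nu)\ge(1-w)c_\chi h(\varphi)+w\big(s\mathcal T-h(\varphi)\big)\ge ws\mathcal T.$$
The identity attains this value, so $\widehat W_1=ws\mathcal T$.

For $p=2$, note that $\|U-I\|_{\rm op}\le h(\varphi)\le s$. Since the blocks have mean zero, the cost per unit mass in block $i$ is
$$|o_i-\varphi(o_i)|^2+s^2W_2^2(\alpha_{\theta_i},U_\#\beta)\ \ge\ s^2W_2^2(\alpha_{\theta_i},\beta)-Cs^3.$$
The identity gives the upper bound $ws^2\mathcal T$. Thus $\widehat W_2^2=ws^2\mathcal T+O(s^3)$.

Since $s^3=o(n^{-2/d})$, both lower bounds follow from (17) and Lemma 8.

### 6.2 Lower bound for Gromov–Wasserstein

We first claim that there is $w\in(0,1/2)$, depending only on $\chi$, with the following property. If $\mu,\nu\ge(1-w)\chi$ are probability measures on $\mathbb B^d$, then every GW-optimal coupling satisfies
$$\pi(\{(a_j,a_j)\})\ge\chi_j/2\qquad(0\le j\le d).\tag{20}$$

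Indeed, coupling the anchors identically gives $\mathrm{GW}^2\le Cw$. Every coupling puts mass at least $1-2w$ on pairs of anchors. So any sequence of optimal couplings with $w\to0$ has a subsequence that converges in norm to a self-coupling of $\chi$ with zero distortion. Such a coupling is the graph of a weight-preserving bijection of the anchors, and this bijection must be the identity. The claim follows. Fix such a $w$.

Use the blocks for exponent $2$. Let $\bar\mu=(1-w)\chi+\frac wB\sum_i\delta_{o_i}$, and define
$$\Gamma_i=\int(o_i-o)(o_i-o)^{\mathsf T}\,d\bar\mu(o).$$
Then $\Gamma_i\succeq\frac12\operatorname{Cov}(\chi)\succeq c_1^2I$ for some $c_1>0$. Put $\Psi_i(x)=o_i+sc_1\Gamma_i^{-1/2}x$, and set
$$\mu_{\boldsymbol\theta}=(1-w)\chi+\frac wB\sum_i(\Psi_i)_\#\alpha_{\theta_i},\qquad \nu=(1-w)\chi+\frac wB\sum_i(\Psi_i)_\#\beta.$$
Block $i$ still lies within distance $s$ of $o_i$.

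*Optimal couplings stay within clusters.* Let $\pi$ be GW-optimal. Differentiating along segments of couplings shows that $\pi$ is also optimal for the linear transport problem with cost
$$k_\pi(x,y)=\int\big(|x-x'|^2-|y-y'|^2\big)^2\,d\pi(x',y').$$
By (20),
$$k_\pi(x,y)\ge c\sum_j\big(|x-a_j|^2-|y-a_j|^2\big)^2\ge c'|x-y|^2.$$
The second inequality holds because differences of the expressions in parentheses equal $2(a_0-a_j)\cdot(x-y)$, and the vectors $a_0-a_j$ span $\mathbb R^d$.

On the unit ball we also have
$$\big||x-x'|^2-|y-y'|^2\big|\le4\big(|x-y|+|x'-y'|\big).$$
Applied to any coupling that stays within clusters, this gives $\mathrm{GW}^2\le Cs^2$. Hence
$$\int|x-y|^2\,d\pi\le C\int k_\pi\,d\pi\le Cs^2.$$
It follows that $k_\pi\le Cs^2$ within clusters, whereas $k_\pi\ge c(\Lambda-2)^2s^2$ between clusters. These constants do not depend on $\Lambda$. For large $\Lambda$, Lemma 1 shows that $\pi$ stays within clusters.

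*The value.* Let $\pi$ now be any coupling that stays within clusters. Take pairs $(x,y)$ and $(x',y')$ in clusters centered at $o$ and $o'$, and write $u=x-y$ and $u'=x'-y'$. Then
$$\big(|x-x'|^2-|y-y'|^2\big)^2=4\big((o-o')\cdot(u-u')\big)^2+O(s^3).$$
The integral of $u$ over each cluster is zero, so the mixed terms vanish after integration. The GW objective of $\pi$ is therefore
$$8\sum_i\int_{\text{block }i}u^{\mathsf T}\Gamma_iu\,d\pi+O(s^3).$$
Minimizing over such couplings gives
$$\mathrm{GW}^2(\mu_{\boldsymbol\theta},\nu)=8c_1^2w\,s^2\mathcal T+O(s^3).$$
Now (17) and Lemma 8 yield $R_n(\mathrm{GW}^2)\ge cn^{-2/d}$.

### 6.3 Upper bounds

The upper bound for $\mathrm{GW}^2$ is [ZGMS, Theorem 4.2]. For $\widehat W_p^p$ with $p\in\{1,2\}$ and $d>2p$, we use the standard entropy argument, as in [Du, CRLVP, HSM].

The infimum defining $\widehat W_p$ may be restricted to $|b|\le4$, so all measures being compared lie in $[-5,5]^d$. Kantorovich potentials can be chosen in a fixed class $\mathcal F_p$ of uniformly bounded, uniformly Lipschitz functions on this cube. For $p=2$, we may also require that $|x|^2-f(x)$ be convex.

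The logarithm of the sup-norm $\epsilon$-covering number of $\mathcal F_p$ is at most $C\epsilon^{-d/p}$. This is due to [KT] for $p=1$ and to [Br] for $p=2$. Composing with the maps $y\mapsto Vy+b$ adds at most $C\log(2/\epsilon)$.

By duality, the error of the plug-in estimator is at most
$$\sup_{f\in\mathcal F_p}\Big|\int f\,d(\mu_n-\mu)\Big|+\sup_{f\in\mathcal F_p,\,V,\,|b|\le4}\Big|\int f(Vy+b)\,d(\nu_n-\nu)(y)\Big|.$$
Dudley's entropy bound shows that its expectation is at most
$$C\inf_{0<a<1}\Big(a+n^{-1/2}\int_a^1\epsilon^{-d/(2p)}\,d\epsilon\Big)\le Cn^{-p/d}.$$
This completes the proof of Theorem B. ∎
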